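\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bnabla}{\overline{\nabla}}
\newcommand{\kmax}{\kappa_{\max}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title[Constant scalar curvature in hyperbolic space]{Hypersurfaces of constant
scalar curvature in hyperbolic space: a short proof of existence with
prescribed asymptotic boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
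We give a short proof of B.~Wang's theorem that, for every $\sigma\in(0,1)$, the
boundary of a smooth bounded mean-convex domain at infinity spans a smooth
complete hypersurface with $H_2^{1/2}=\sigma$ in hyperbolic space. Earlier proofs
rest on refined concavity inequalities for the elementary symmetric polynomials.
We instead cut off the curvature along totally geodesic hemispheres, after which
ordinary concavity and one maximum principle computation suffice. The same proof
covers every curvature function in the class of Guan and Spruck, and so removes
the restriction $\sigma>\sigma_0$ from their existence theorem.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $n\ge2$. In the upper half-space model of hyperbolic space $\bH^{n+1}$, the
hyperplane $\bR^n\times\{0\}$ lies at infinity. Anderson \cite{Anderson} showed
that closed submanifolds at infinity are spanned by complete area minimizing
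varieties. Guan and Spruck \cite{GS} studied the following fully nonlinear version
of this asymptotic Plateau problem.

\begin{quote}
Let $f$ be a symmetric function on a cone $K\subset\bR^n$, let $0<\sigma<1$, and
let $\Gamma=\partial\Omega$, where $\Omega\subset\bR^n$ is a smooth bounded
domain. Find a smooth complete hypersurface $\Sigma\subset\bH^{n+1}$ with
principal curvatures $\kappa[\Sigma]$ such that
\begin{equation}\label{problem}
\kappa[\Sigma]\in K,\qquad f(\kappa[\Sigma])=\sigma,\qquad
\partial_\infty\Sigma=\Gamma .
\end{equation}
\end{quote}

Their assumptions are these. The cone $K$ is open, convex and symmetric, and
contains the positive cone. The function $f\in C^\infty(K)\cap C(\overline K)$
satisfies
\begin{equation}\label{structure}
\begin{gathered}
f>0\ \text{ and }\ f_i:=\partial f/\partial\lambda_i>0\ \text{ in }K,\qquad
f=0\ \text{ on }\partial K,\\
f\text{ is concave and homogeneous of degree one},\qquad f(1,\dots,1)=1,
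\end{gathered}
\end{equation}
and, for some $\varepsilon_0>0$,
\begin{equation}\label{growth}
\lim_{R\to\infty}f(\lambda_1,\dots,\lambda_{n-1},\lambda_n+R)\ge1+\varepsilon_0
\quad\text{uniformly for $\lambda$ near }(1,\dots,1).
\end{equation}
Let $H_k$ be the normalized $k$-th elementary symmetric polynomial, with $H_0=1$,
and let $K_k=\{H_1>0,\dots,H_k>0\}$. The assumptions hold for
$f=(H_k/H_l)^{1/(k-l)}$ on $K_k$ whenever $0\le l<k\le n$; see \cite{CNS} and
\cite[Section 1]{GS}. The choice $f=H_2^{1/2}$ prescribes the scalar curvature.

Guan and Spruck solved \eqref{problem} for mean-convex $\Gamma$ when
$\sigma>\sigma_0\approx0.37$, and wrote that they expected the result for all
$\sigma\in(0,1)$. Xiao \cite{Xiao} lowered the threshold to about $0.146$. When
$K$ is the positive cone, the whole range is covered by the work of Guan, Spruck,
Szapiel and Xiao \cite{GSS,GS-convex,GSX}. For the scalar curvature, the whole
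range was reached by Lu \cite{Lu} for $n=3$ and by Wang \cite{Wang} in general.
Our purpose is to give a simpler proof of Wang's theorem.

\begin{theorem}[Wang \cite{Wang}]\label{scalar}
Let $\Omega\subset\bR^n$ be a smooth bounded domain whose boundary $\Gamma$ is
mean-convex, and let $0<\sigma<1$. There is a smooth complete hypersurface
$\Sigma\subset\bH^{n+1}$ with
\[
\kappa[\Sigma]\in K_2,\qquad H_2^{1/2}(\kappa[\Sigma])=\sigma,\qquad
\partial_\infty\Sigma=\Gamma .
\]
\end{theorem}

Here mean-convex means that the Euclidean mean curvature of $\Gamma$ for the inner
normal is nonnegative. If $\Omega$ is allowed to have several components, they are
treated one at a time. No special property of $H_2$ enters our argument, and we
obtain Theorem \ref{scalar} as the case $f=H_2^{1/2}$, $K=K_2$ of the following
statement.

\begin{theorem}\label{general}
Let $f$ satisfy \eqref{structure} and \eqref{growth}, and let $\Omega$ and $\sigma$
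be as in Theorem \ref{scalar}. Then \eqref{problem} has a smooth complete solution
with bounded principal curvatures. It is the graph of a function
$u\in C^\infty(\Omega)\cap C^{0,1}(\overline\Omega)$ that is positive in $\Omega$
and vanishes on $\partial\Omega$.
\end{theorem}

Like the earlier proofs, ours starts from the Dirichlet problem
\begin{equation}\label{approx}
\kappa[u]\in K,\quad f(\kappa[u])=\sigma\quad\text{in }\overline\Omega,\qquad
u=\varepsilon\quad\text{on }\partial\Omega,
\end{equation}
where $u>0$ and $\kappa[u]$ denotes the hyperbolic principal curvatures of the
graph of $u$. Guan and Spruck solved \eqref{approx} for all $\sigma\in(0,1)$ and
all small $\varepsilon>0$, but with a curvature bound of order $\varepsilon^{-2}$.
The difficulty is to bound the curvature independently of $\varepsilon$.

The obstacle in the maximum principle is a negative multiple of $\sum f_i$. Wang
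\cite{Wang} overcomes it by combining the almost-Jacobi inequality of Shankar and
Yuan \cite{SY} with a reduction to the semi-convex case and a finely tuned
exponent. The more recent proof of Mei and Yan \cite{MY}, which covers $H_k$ for
$2\le k\le n-1$, rests on a concavity inequality of Yan \cite{Yan}; so does the
treatment in \cite{Wang-k}.

We produce a positive multiple of $\sum f_i$ directly, by multiplying the test
function by $\eta^4$, where $\eta>0$ satisfies $\bnabla^2\eta=\eta\,\bar g$ in
$\bH^{n+1}$. The obvious choice $\eta=1/x_{n+1}$ costs a power of $\max u/\min u$,
which is unbounded as $\varepsilon\to0$. Near $\Gamma$ we therefore take for $\eta$
the hyperbolic sine of the signed distance to the totally geodesic hemisphere over
a ball that touches $\Gamma$ from inside. This function is bounded above on the
graph and negative on its boundary. Moreover, the hemisphere leaves $\Gamma$
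vertically while the graph has bounded slope, so the graph runs underneath the
hemisphere, at a definite hyperbolic distance from it. As the ball rolls along
$\Gamma$, we get a curvature bound in a collar of fixed width. Outside the collar
$\max u/\min u$ is bounded, and the obvious choice finishes the proof.

\begin{remark}\label{credit}
The computation is built from known devices. The quotient
$\kmax/(\nu^{n+1}-a)$ is the test function of Guan, Spruck and Szapiel
\cite{GSS,GS}, and the use of a power of the height as a weight goes back to
\cite[Theorem 5.2]{GSS}. Using a high power of a cutoff, and dividing the indices
according to whether the third order terms coming from concavity are strong enough,
is the method of Sheng, Urbas and Wang \cite{SUW} for Pogorelov estimates with
affine boundary data; hemispheres are the hyperbolic counterpart of their
hyperplanes. Sui and Sun \cite{SS} have already carried that method to $\bH^{n+1}$,
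for prescribed $k$-curvature over a ball; see also Jiao and Jiao \cite{JJ}. What we
add is the observation that hemispheres control a whole collar of an arbitrary
$\Gamma$, and that this is all that was missing.
\end{remark}

Other curvature functions have been handled individually: $H_{n-1}$ by Lu
\cite{Lu}, $H_k/H_{k-1}$ and $H_{n-2}$ by Wang \cite{Wang-quot,Wang-II}, and the
geometric mean of the $p$-fold sums of the principal curvatures by Shi and Sui
\cite{ShiSui}. The question for general $f$ is raised again in \cite{MY}, and to
our knowledge Theorem \ref{general} is new in that generality.

Section \ref{prelim} derives the identities and the height bound that we need, and
states the result quoted from \cite{GS}. Section \ref{estimate} proves the curvature
estimate and then Theorem \ref{general}.

\section{Preliminaries}\label{prelim}

We write $\bar g=x_{n+1}^{-2}\sum dx_\alpha^2$ for the metric of
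$\bH^{n+1}=\{(x,x_{n+1}):x\in\bR^n,\ x_{n+1}>0\}$ and $\bnabla$ for its connection.
Let $\Sigma$ be the graph of a smooth function $u>0$. Its upward Euclidean unit
normal is $\nu$, its hyperbolic unit normal is $\bn=u\nu$, and we put
\[
\theta:=\nu^{n+1}=(1+|Du|^2)^{-1/2}.
\]
In a local hyperbolic orthonormal frame $\tau_1,\dots,\tau_n$ on $\Sigma$, the
second fundamental form is $h_{ij}=\bar g(\bnabla_{\tau_i}\tau_j,\bn)$, and further
subscripts denote covariant derivatives on $\Sigma$. The hyperbolic and Euclidean
principal curvatures are related by
\begin{equation}\label{relation}
\kappa_i=u\tilde\kappa_i+\theta .
\end{equation}
The tensor $h_{ijk}$ is symmetric by the Codazzi equations. At a point where
$h_{ij}=\kappa_i\delta_{ij}$, the Gauss equation and the Ricci identity give
\begin{equation}\label{commute}
h_{11ii}=h_{ii11}+(\kappa_1\kappa_i-1)(\kappa_1-\kappa_i).
\end{equation}

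From now on $f$ satisfies \eqref{structure}, and $\kappa\in K$ and
$f(\kappa)=\sigma\in(0,1)$ on $\Sigma$. Let $F(A)$ be the value of $f$ at the
eigenvalues of the symmetric matrix $A$, and let $F^{ij}$, $F^{ij,kl}$ be the
derivatives of $F$ at $(h_{ij})$. We always compute at a point where $h_{ij}$ is
diagonal, so that $F^{ij}=f_i\delta_{ij}$, and we set
\[
Lv=\sum_i f_iv_{ii},\qquad T=\sum_i f_i,\qquad P=\sum_i f_i\kappa_i^2 .
\]
Euler's identity and the tangent plane inequalities for $f$ at $\kappa$ and at
$(1,\dots,1)$ give
\begin{equation}\label{basic}
\sum_i f_i\kappa_i=\sigma,\qquad T\ge1,\qquad \sum_i\kappa_i\ge n\sigma .
\end{equation}
In particular the largest principal curvature $\kmax$ is positive, and
$|\kappa_i|\le(n-1)\kmax$ for all $i$. Differentiating $F(h_{ij})=\sigma$ gives
\begin{equation}\label{diff}
\sum_i f_ih_{iik}=0,\qquad
\sum_i f_ih_{ii11}=-\sum_{i,j,k,l}F^{ij,kl}h_{ij1}h_{kl1}.
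\end{equation}
We also use the standard formula \cite[Theorem 5.1]{Andrews}: for every symmetric
matrix $B$,
\begin{equation}\label{second}
-\sum_{i,j,k,l}F^{ij,kl}B_{ij}B_{kl}
=-\sum_{i,j}f_{ij}B_{ii}B_{jj}
+2\sum_{i<j}\frac{f_j-f_i}{\kappa_i-\kappa_j}B_{ij}^2 ,
\end{equation}
with the quotient read as a limit if $\kappa_i=\kappa_j$. Since $f$ is concave and
symmetric, the first term on the right and each of the quotients are nonnegative.

By a \emph{weight} we mean one of the functions
\[
\ell=\frac1{x_{n+1}},\qquad
\eta_{y,r}=\frac{r^2-|x-y|^2-x_{n+1}^2}{2r\,x_{n+1}}\qquad(y\in\bR^n,\ r>0).
\]

\begin{lemma}\label{weights}
Every weight $\eta$ satisfies $\bnabla^2\eta=\eta\,\bar g$. Moreover
$|\bnabla\ell|=\ell$ and $|\bnabla\eta_{y,r}|^2=1+\eta_{y,r}^2$. On $\Sigma$,
\begin{equation}\label{Leta}
\eta_{ij}=\eta\,\delta_{ij}+\bn(\eta)\,h_{ij},\qquad
L\eta=\eta T+\sigma\,\bn(\eta)\ge\eta T-\sigma|\bnabla\eta| .
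\end{equation}
\end{lemma}

\begin{proof}
Write $t=x_{n+1}$ and $\rho=t\eta$, and let $D$ denote Euclidean differentiation in
$\bR^{n+1}$. Then $D^2\rho=cI$ and $\partial_t\rho=ct$, where $c=0$ for $\ell$ and
$c=-1/r$ for $\eta_{y,r}$. Hence $\partial_t\eta=c-\eta/t$, and the Christoffel
symbols of $\bar g$ give
\[
\bnabla^2\eta=\frac1t\bigl(D^2(t\eta)-(\partial_t\eta)I\bigr)=\frac{\eta}{t^2}\,I
=\eta\,\bar g .
\]
Next, $|\bnabla\eta|^2=|D\rho-\eta\,Dt|^2=|D\rho|^2-2c\rho+\eta^2$, and
$|D\rho|^2-2c\rho$ equals $0$ in the first case and $1$ in the second. Finally,
\eqref{Leta} follows from the Gauss formula and \eqref{basic}.
\end{proof}

The next identities are well known; see \cite[Lemma 4.3]{GS-convex}.

\begin{lemma}\label{angle}
Put $p_i=\ell_i/\ell$, so that $|p_i|\le1$. Then
\[
\theta_i=(\kappa_i-\theta)p_i,\qquad
L\theta=\sigma(1+\theta^2)-\theta(T+P)-2\sum_i f_ip_i\theta_i .
\]
\end{lemma}

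\begin{proof}
Let $s=\theta\ell=-\bn(\ell)$. Since $\bnabla^2\ell(\tau_i,\bn)=0$ and
$\bnabla_{\tau_i}\bn=-\sum_jh_{ij}\tau_j$, we have $s_i=\sum_jh_{ij}\ell_j$, which
gives the first identity. Differentiating again and using the Codazzi equations,
\eqref{diff} and \eqref{Leta}, we find $Ls=\sigma\ell-sP$. Also
$L\ell=\ell T-\sigma s$. Insert these in
$\ell\,L\theta=Ls-\theta L\ell-2\sum f_i\theta_i\ell_i$.
\end{proof}

Let $d(x)=\dist(x,\partial\Omega)$. The following lemma is the comparison with
equidistant spheres from \cite[Section 3]{GS}, expressed in terms of weights.

\begin{lemma}\label{height}
Let $\Sigma$ be the graph of a solution $u\in C^\infty(\overline\Omega)$ of
\eqref{approx}. If $B_r(y)\subset\Omega$, then $\eta_{y,r}<0$ on $\partial\Sigma$ and
\[
\eta_{y,r}\le b:=\frac{\sigma}{\sqrt{1-\sigma^2}}\quad\text{on }\Sigma .
\]
Consequently $u\ge(1-\sigma)d$ in $\Omega$.
\end{lemma}

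\begin{proof}
On $\partial\Sigma$ we have $|x-y|\ge r$, so $\eta=\eta_{y,r}$ is negative there. At
a positive maximum of $\eta$, \eqref{Leta} and $T\ge1$ give
$0\ge L\eta\ge\eta-\sigma\sqrt{1+\eta^2}$, that is, $\eta\le b$. Taking $r=d(y)$ and
evaluating above $y$, we get $d^2-u^2\le2b\,du$. Hence
$d\le(b+\sqrt{1+b^2})\,u\le u/(1-\sigma)$.
\end{proof}

The only existence result that we quote is the solvability of \eqref{approx} for
fixed $\varepsilon$, together with the gradient bound.

\begin{proposition}[Guan--Spruck {\cite[Theorem 1.2]{GS}}]\label{GSthm}
Let $f$ satisfy \eqref{structure} and \eqref{growth}, let $\Omega$ be a smooth
bounded domain with mean-convex boundary, and let $0<\sigma<1$. For every
sufficiently small $\varepsilon>0$, problem \eqref{approx} has a solution
$u^\varepsilon\in C^\infty(\overline\Omega)$, and
$\sqrt{1+|Du^\varepsilon|^2}\le1/\sigma$ in $\Omega$.
\end{proposition}

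\section{The curvature estimate}\label{estimate}

Fix $r>0$ such that every point of $\partial\Omega$ lies on the boundary of a ball
of radius $r$ contained in $\Omega$, and put $\delta=\sigma^2r/8$.

\begin{theorem}\label{curv}
Let $0<\varepsilon\le\delta$, and let $u\in C^\infty(\overline\Omega)$ solve
\eqref{approx} with $\theta\ge\sigma$. Then
\[
\kmax\le C(n,\sigma)\Bigl(\frac{\diam\Omega}{r}\Bigr)^4
\qquad\text{wherever }d\ge\varepsilon .
\]
\end{theorem}

\begin{proof}
Let $\Sigma$ be the graph of $u$ and let $a=\sigma/2$, so that $a\le\theta-a\le1$.
For a weight $\eta$, consider on $\Sigma$ the continuous function
\[
W=\frac{\eta^4\,\kmax}{\theta-a}.
\]

\begin{claim}\label{point}
If $W$ has a local maximum at an interior point $X_0$ with $\eta(X_0)>0$, then
\[
\eta\,\kmax\le C_0|\bnabla\eta|\quad\text{at }X_0,\qquad\text{where }C_0=360n/a^2 .
\]
\end{claim}

\begin{proof}[Proof of Claim \ref{point}]
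Choose an orthonormal basis at $X_0$ with $h_{ij}=\kappa_i\delta_{ij}$ and
$\kappa_1=\kmax$, and extend it by parallel transport along the geodesics of
$\Sigma$ from $X_0$. Then $h_{11}\le\kmax$, with equality at $X_0$, so the smooth
function $\log h_{11}-\log(\theta-a)+4\log\eta$ has a local maximum at $X_0$. At
this point put
\[
\alpha_i=\frac{h_{11i}}{\kappa_1},\qquad\beta_i=\frac{\theta_i}{\theta-a},\qquad
\gamma_i=\frac{\eta_i}{\eta},\qquad Z=\frac{|\bnabla\eta|}{\eta}.
\]
By Lemmas \ref{weights} and \ref{angle} we have $Z\ge1$, $|\gamma_i|\le Z$ and
$|\beta_i|\le(|\kappa_i|+1)/a$. Suppose, contrary to the claim, that
$\kappa_1>C_0Z$. The conditions for a maximum are
\begin{gather}
\alpha_i=\beta_i-4\gamma_i,\label{crit1}\\
0\ge\frac1{\kappa_1}\sum_if_ih_{11ii}-\frac{L\theta}{\theta-a}+4\frac{L\eta}{\eta}
+\sum_if_i(\beta_i^2-\alpha_i^2-4\gamma_i^2).\label{crit2}
\end{gather}

Let
\[
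J=\{i:\ f_i\kappa_1^2>16P\}.
\]
Since $P\ge f_1\kappa_1^2$ and $P\ge f_i\kappa_i^2$, each $i\in J$ satisfies
$f_1<f_i/16$ and $|\kappa_i|<\kappa_1/4$. Hence $1\notin J$ and
\[
2\kappa_1\frac{f_i-f_1}{\kappa_1-\kappa_i}\ge2\cdot\frac45\cdot\frac{15}{16}f_i
=\frac32f_i\qquad(i\in J).
\]
Apply \eqref{second} with $B_{ij}=h_{ij1}$, and keep only the terms with
$B_{1i}=h_{11i}$, $i\in J$. Together with \eqref{commute}, \eqref{basic} and
\eqref{diff}, this gives
\[
\frac1{\kappa_1}\sum_if_ih_{11ii}\ge\frac32\sum_{i\in J}f_i\alpha_i^2
+\sigma\kappa_1-T-P .
\]
Since $\theta/(\theta-a)\ge1+a$ and $\sigma(1+\theta^2)/(\theta-a)\le4$,
Lemma \ref{angle} and \eqref{Leta} give
\[
-\frac{L\theta}{\theta-a}\ge(1+a)(T+P)-4-2\sum_if_i|\beta_i|,\qquad
4\frac{L\eta}{\eta}\ge4T-4\sigma Z .
\]
Inserting these three bounds in \eqref{crit2}, and writing
$E_i=\beta_i^2-\alpha_i^2-4\gamma_i^2-2|\beta_i|$, we obtain
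\begin{equation}\label{main}
0\ge\sigma(\kappa_1-4Z)-4+4T+aP
+\sum_{i\in J}f_i\Bigl(E_i+\frac32\alpha_i^2\Bigr)+\sum_{i\notin J}f_iE_i .
\end{equation}

For $i\in J$, we eliminate $\gamma_i$ by \eqref{crit1} and complete squares:
\[
E_i+\frac32\alpha_i^2=\frac14(\alpha_i+\beta_i)^2+\frac12(|\beta_i|-2)^2-2\ge-2 .
\]
For $i\notin J$, we eliminate $\alpha_i$ instead:
\[
E_i=8\beta_i\gamma_i-20\gamma_i^2-2|\beta_i|\ge-10Z|\beta_i|-20Z^2 .
\]
For such $i$ we have $f_i\le16P/\kappa_1^2$, and so
$f_i|\kappa_i|\le\sqrt{f_iP}\le4P/\kappa_1$. As $\kappa_1\ge Z\ge1$ and $a<1/2$, it
follows that $f_i|\beta_i|\le20P/(a\kappa_1)$ and
\[
f_iE_i\ge-\frac{200\,Z}{a\kappa_1}P-\frac{320\,Z^2}{\kappa_1^2}P
\ge-\frac{360\,Z}{a\kappa_1}P .
\]
Thus \eqref{main} yields
\[
0\ge\bigl[\sigma(\kappa_1-4Z)-4\bigr]+2T+aP\Bigl(1-\frac{C_0Z}{\kappa_1}\Bigr).
\]
All three terms on the right are positive, because $\kappa_1>C_0Z$ and
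$\sigma(C_0-4)>4$. This contradiction proves the claim.
\end{proof}

We apply Claim \ref{point} twice. Since $|Du|\le1/\sigma$, we have
$u\le\varepsilon+d/\sigma$. With Lemma \ref{height}, this gives
\begin{equation}\label{comparable}
(1-\sigma)d\le u\le2d/\sigma\qquad\text{wherever }d\ge\varepsilon .
\end{equation}

\begin{claim}\label{collar}
There is $C_1=C_1(n,\sigma)$ such that $\kmax\le C_1$ wherever
$\varepsilon\le d\le\delta$.
\end{claim}

\begin{proof}[Proof of Claim \ref{collar}]
Let $\varepsilon\le d(x)\le\delta$ and $X=(x,u(x))$. Let $B_r(y)\subset\Omega$ be the
ball tangent to $\partial\Omega$ at a boundary point nearest to $x$, so that
$|x-y|=r-d(x)$. Take $\eta=\eta_{y,r}$. By \eqref{comparable} and the choice of
$\delta$ we have $u^2\le4d^2/\sigma^2\le rd/2$ at $x$, and therefore
\[
\eta(X)=\frac{2rd-d^2-u^2}{2ru}\ge\frac{d}{4u}\ge\frac\sigma8 .
\]
By Lemma \ref{height}, the compact set $\Sigma\cap\{\eta\ge0\}$ does not meet
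$\partial\Sigma$, and $\eta\le b$ on it. The maximum of $W$ over this set is
positive, so it is attained at an interior point $X_0$ with $\eta(X_0)>0$. Claim
\ref{point} and Lemma \ref{weights} now give
\[
(\sigma/8)^4\,\kmax(X)\le W(X)\le W(X_0)\le\frac{C_0}{a}\,b^3\sqrt{1+b^2}.\qedhere
\]
\end{proof}

It remains to treat the compact part $\Sigma'$ of $\Sigma$ that lies over
$\{d\ge\delta\}$. Take $\eta=\ell=1/u$, and let $X_0$ maximize $W$ over $\Sigma'$. If
$d=\delta$ at $X_0$, then $\kmax(X_0)\le C_1$ by Claim \ref{collar}. Otherwise
$\kmax(X_0)\le C_0$ by Claim \ref{point}, since $|\bnabla\ell|=\ell$. In both cases,
$W\le W(X_0)$ and \eqref{comparable} imply that, on $\Sigma'$,
\[
\kmax\le\frac{C_0+C_1}{a}\Bigl(\frac{\max_{\Sigma'}u}{\min_{\Sigma'}u}\Bigr)^4
\le\frac{C_0+C_1}{a}\Bigl(\frac{2\diam\Omega}{\sigma(1-\sigma)\delta}\Bigr)^4 .
\]
Together with Claim \ref{collar}, this proves the theorem.
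\end{proof}

\begin{proof}[Proof of Theorems \ref{general} and \ref{scalar}]
Let $u^\varepsilon$ be given by Proposition \ref{GSthm}, with $\varepsilon\le\delta$.
Its graph satisfies $\theta\ge\sigma$. By Theorem \ref{curv} and \eqref{basic}, on
$\{d\ge\varepsilon\}$ the vector $\kappa[u^\varepsilon]$ lies in
\[
S=\{\lambda\in\overline K:\ f(\lambda)=\sigma,\ |\lambda|\le C\},
\]
where $C$ does not depend on $\varepsilon$. Since $f=0$ on $\partial K$, the set $S$
is a compact subset of $K$.

On any compact subset of $\Omega$, and for small $\varepsilon$, we have uniform
bounds for $u^\varepsilon$, $1/u^\varepsilon$ and $Du^\varepsilon$ by
\eqref{comparable} and $\theta\ge\sigma$, and then for $D^2u^\varepsilon$ by
\eqref{relation}. The equation $f(\kappa[u])=\sigma$ is concave in $D^2u$, and by the
compactness of $S$ it is uniformly elliptic along these solutions on that subset.
The interior Evans--Krylov and Schauder estimates \cite[Chapters 17 and 6]{GT} thus
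bound all derivatives of $u^\varepsilon$ locally uniformly. A subsequence converges
in $C^\infty_{\rm loc}(\Omega)$, as $\varepsilon\to0$, to a function $u$ with
\[
\kappa[u]\in S,\qquad|Du|\le1/\sigma,\qquad(1-\sigma)d\le u\le2d/\sigma .
\]
So $u$ is positive in $\Omega$ and extends by zero to a Lipschitz function on
$\overline\Omega$. Its graph over $\Omega$ is a closed subset of $\bH^{n+1}$, hence
complete, and its asymptotic boundary is exactly $\Gamma$. This proves Theorem
\ref{general}. Taking $f=H_2^{1/2}$ and $K=K_2$ gives Theorem \ref{scalar}.
\end{proof}

\begin{remark}
Mean-convexity and \eqref{growth} enter only through Proposition \ref{GSthm}. Unlike
\cite{Wang,MY}, we need no curvature bound on the boundary of the approximating
graphs that is uniform in $\varepsilon$. On the other hand, those papers compare the
curvature with its boundary values by a constant that does not depend on $\Omega$,
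whereas the constant in Theorem \ref{curv} involves $\diam\Omega/r$. This makes no
difference to the existence theorem.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Anderson} M.~T.~Anderson, \emph{Complete minimal varieties in hyperbolic
space}, Invent. Math. \textbf{69} (1982), 477--494.

\bibitem{Andrews} B.~Andrews, \emph{Pinching estimates and motion of hypersurfaces
by curvature functions}, J. Reine Angew. Math. \textbf{608} (2007), 17--33.

\bibitem{CNS} L.~Caffarelli, L.~Nirenberg and J.~Spruck, \emph{The Dirichlet problem
for nonlinear second order elliptic equations III: Functions of the eigenvalues of
the Hessian}, Acta Math. \textbf{155} (1985), 261--301.

\bibitem{GT} D.~Gilbarg and N.~S.~Trudinger, \emph{Elliptic partial differential
equations of second order}, 2nd ed., Springer, 1983.

\bibitem{GS} B.~Guan and J.~Spruck, \emph{Hypersurfaces of constant curvature in
hyperbolic space II}, J. Eur. Math. Soc. \textbf{12} (2010), 797--817.

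\bibitem{GS-convex} B.~Guan and J.~Spruck, \emph{Convex hypersurfaces of constant
curvature in hyperbolic space}, Surveys in Geometric Analysis and Relativity, Adv.
Lect. Math. \textbf{20}, International Press, 2011, 241--257.

\bibitem{GSS} B.~Guan, J.~Spruck and M.~Szapiel, \emph{Hypersurfaces of constant
curvature in hyperbolic space I}, J. Geom. Anal. \textbf{19} (2009), 772--795.

\bibitem{GSX} B.~Guan, J.~Spruck and L.~Xiao, \emph{Interior curvature estimates and
the asymptotic Plateau problem in hyperbolic space}, J. Differential Geom.
\textbf{96} (2014), 201--222.

\bibitem{JJ} H.~Jiao and Y.~Jiao, \emph{The Pogorelov estimates for degenerate
curvature equations}, arXiv:2207.00863.

\bibitem{Lu} S.~Lu, \emph{On the asymptotic Plateau problem in hyperbolic space},
arXiv:2206.00161.

\bibitem{MY} X.~Mei and J.~Yan, \emph{The asymptotic Plateau problem for
hypersurfaces of constant $H_k$ curvature in hyperbolic space}, arXiv:2609.01104.

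\bibitem{SY} R.~Shankar and Y.~Yuan, \emph{Hessian estimates for the sigma-2 equation
in dimension four}, Ann. of Math. (2) \textbf{201} (2025), 489--513.

\bibitem{SUW} W.~Sheng, J.~Urbas and X.-J.~Wang, \emph{Interior curvature bounds for
a class of curvature equations}, Duke Math. J. \textbf{123} (2004), 235--264.

\bibitem{ShiSui} S.~Shi and Z.~Sui, \emph{The asymptotic Plateau problem for
$p$-convex hypersurfaces in hyperbolic space}, arXiv:2609.34751.

\bibitem{SS} Z.~Sui and W.~Sun, \emph{Smooth solutions to asymptotic Plateau type
problem in hyperbolic space}, arXiv:2104.09751.

\bibitem{Wang-quot} B.~Wang, \emph{Curvature estimates for hypersurfaces of constant
curvature in hyperbolic space}, arXiv:2205.13739.

\bibitem{Wang} B.~Wang, \emph{Hypersurfaces of constant scalar curvature in
hyperbolic space with prescribed asymptotic boundary at infinity}, arXiv:2408.07656.

\bibitem{Wang-II} B.~Wang, \emph{Curvature estimates for hypersurfaces of constant
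curvature in hyperbolic space II}, arXiv:2505.00760.

\bibitem{Wang-k} B.~Wang, \emph{Hypersurfaces of constant higher order mean curvature
in hyperbolic space with prescribed asymptotic boundary at infinity},
arXiv:2609.01565.

\bibitem{Xiao} L.~Xiao, \emph{Curvature flow of complete hypersurfaces in hyperbolic
space}, Geom. Dedicata \textbf{164} (2013), 357--383.

\bibitem{Yan} J.~Yan, \emph{Global curvature estimates for $\sigma_k$ curvature
equations with $k\ge n/2$}, arXiv:2608.25665.

\end{thebibliography}

\end{document}
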